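\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\V}{\mathcal{V}}
\newcommand{\m}[1]{\mathbb{#1}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Cg}{\operatorname{Cg}}
\newcommand{\Sg}{\operatorname{Sg}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Residually Finite Taylor Varieties -- Two Finiteness Theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every residually finite variety of finite type with a Taylor
term has a finite residual bound and a finite equational basis. Local
finiteness is not assumed. The first conclusion settles Pixley's problem for
Taylor varieties. The second extends the finite basis theorems of Baker,
McKenzie, Willard, and Kearnes, Szendrei and Willard to all varieties that
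satisfy a nontrivial idempotent Maltsev condition.
\end{abstract}
\maketitle

\section{Introduction}
In 1969, Ol'shanskii \cite{Ol} proved that a residually finite variety of
groups is generated by one finite group. A variety is \emph{residually
finite} if its subdirectly irreducible members are all finite, and it has a
\emph{finite residual bound} if their sizes are bounded by an integer.
Quackenbush \cite{Qu} asked whether the first property implies the second for
finitely generated varieties. Pixley's problem asks the same for varieties of
finite type, originally congruence distributive ones, with no assumption of
finite generation. Some hypothesis is needed, as the variety of sets with a
permutation and its inverse shows. Kearnes and Willard \cite{KW} proved the
implication for congruence $\wedge$-semidistributive varieties of finite
type. They later announced \cite{KW2} that Ol'shanskii's conclusion holds for
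varieties of finite type satisfying a nontrivial congruence identity.

A parallel line of work, prompted by Park's Conjecture \cite{Park}, derives a
finite equational basis from a finite residual bound. This was done by Baker
\cite{Baker} for congruence distributive varieties, by McKenzie \cite{McK87}
for congruence modular varieties, and by Willard \cite{W00} for congruence
$\wedge$-semidistributive varieties. Kearnes, Szendrei and Willard \cite{KSW}
unified the three results under the hypothesis of a difference term.

Each of these hypotheses implies the existence of a Taylor term, which is the
weakest nontrivial idempotent Maltsev condition \cite{Taylor}. Two questions
therefore remain (see \cite{W17} and \cite{KSW}, respectively). Suppose that
$\V$ is a variety of finite type with a Taylor term.
\begin{enumerate}
  \item If $\V$ is residually finite, must it have a finite residual bound?
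  \item If $\V$ has a finite residual bound, must it be finitely based?
\end{enumerate}
We prove that the answer to each is yes.

One obstacle is Moore's result \cite{Moore} that such a variety need not
have definable principal subcongruences or bounded Maltsev depth. Moore takes
a sequence of subpowers, each with a distinguished minimal congruence, and
follows a pair of that congruence through one fundamental translation at a
time. A translation repairs at most one coordinate, so the number needed to
\emph{reach a prescribed pair} is unbounded. In his examples, however, a
single coordinate decides whether the two entries \emph{remain distinct}. We
consider the monoliths of an arbitrary
sequence of subdirectly irreducible algebras, and find that residual
finiteness always bounds the depth needed to keep a pair distinct (Lemma
\ref{lem:pump}). By Moore's result we cannot expect to define minimal
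congruences by a formula. We instead carry the monolith into an ultraproduct
as an extra relation, and study the polynomials that collapse it.

Several other ideas are borrowed. Ultraproducts of subdirectly irreducible
algebras are used for finite basis proofs by J\'onsson \cite{Jo}. Shortening
a polynomial inside a finite quotient goes back to \cite{Baker, W00}, and
Lemma \ref{lem:dense} is modeled on the compactness argument of \cite{KW}.
Twin polynomials are applied to residual smallness in \cite{KK}. Lemma
\ref{lem:abelian} adapts a construction of Freese and McKenzie \cite{FM}.

\section{Twin Polynomials}
A \emph{Taylor term} for a variety is an idempotent term $t$ which satisfies,
for each argument position $i$, an identity $t(\bar u)\approx t(\bar v)$ where
$\bar u,\bar v$ are tuples of the variables $x,y$ with $u_i=x$ and $v_i=y$.
\emph{From now on $\V$ is a residually finite variety of finite type with a
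Taylor term.} Thus any two distinct elements of a member of $\V$ are
separated by a homomorphism to a finite algebra.

A \emph{polynomial over} a set $A$ is a term with parameters from $A$. It acts
on any algebra containing $A$, and on homomorphic images of that algebra.
Polynomials are unary unless the context shows otherwise. A pair $w=(x,y)$ is
\emph{proper} if $x\neq y$, and we write $p(w)=(p(x),p(y))$. A polynomial $p$
\emph{collapses} a binary relation $R$ if no $p(w)$ with $w\in R$ is proper.
For a congruence $\alpha$, the polynomials $t(x,\bar c)$ and $t(x,\bar c')$
are \emph{$\alpha$-twins} if $c_i\mathrel{\alpha}c_i'$ for all $i$.

A congruence $\alpha$ is \emph{abelian} if
\[
  t(\bar c,v)=t(\bar c',v) \qquad\text{implies}\qquad
  t(\bar c,u)=t(\bar c',u)
\]
whenever $t$ is a polynomial, $c_i\mathrel{\alpha}c_i'$ for all $i$, and
$u\mathrel{\alpha}v$. In that case $\alpha$-twins identify the same pairs of
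$\alpha$. A ternary operation $m$ is \emph{Maltsev on} a set $W$ if it
preserves $W$ and $m(x,x,y)=y=m(y,x,x)$ for $x,y\in W$.

We use four standard facts. The first two come from tame congruence theory.
\begin{enumerate}
  \item[(F1)] A locally finite variety with a Taylor term has a term $d$ that
  is Maltsev on every class of every abelian congruence of its members
  \cite[Theorems 7.12 and 9.6]{HM}.

  \item[(F2)] Let $\nu$ be a minimal congruence of a finite algebra. There is
  a polynomial $e=e\circ e$, with image $U$, such that $\nu|_U$ contains a
  proper pair and every polynomial preserving $U$ either permutes $U$ or
  collapses $\nu|_U$. If $\nu$ is not abelian, then $\nu|_U$ has just one
  nontrivial class. This class has two elements, and a binary polynomial
  restricts to a semilattice operation on it \cite[Chapters 2, 4 and 5]{HM}.

  \item[(F3)] If $\alpha$ is abelian and a term $d$ is Maltsev on its classes,
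  then each class, with any choice of zero, is an abelian group in which
  $d(x,y,z)=x-y+z$. Every polynomial $f$ is affine on products of classes.
  (The expression
  $d(f(d(\bar x,\bar y,\bar u)),f(\bar u),f(\bar z))$ is independent of
  $\bar u$ when $\bar x=\bar y$, and hence for all $\bar x$. Comparing
  $\bar u=\bar y$ with $\bar u=\bar z$ shows that $f$ commutes with $d$.)

  \item[(F4)] Suppose that a polynomial $m$ is Maltsev on $W$, and that $u,v$
  are joined by a Maltsev chain for $\Cg(w)$ that lies in $W$. Then
  $(u,v)=p(w)$ for a single polynomial $p$. (The pairs $p(w)$ in $W^2$ form a
  reflexive relation closed under $m$, hence an equivalence relation.) Such
  an $m$ exists if $W$ is a finite quasigroup under a binary polynomial,
  since the divisions are then obtained by iterating the multiplication.
\end{enumerate}

\begin{defn}
For a congruence $\nu$, let $Z(\nu)$ be the set of pairs $(c,c')$ such that,
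for every binary polynomial $f$, the polynomial $f(x,c)$ collapses $\nu$ if
and only if $f(x,c')$ does.
\end{defn}

This is an equivalence relation closed under polynomials, so it is a
congruence. By changing one parameter at a time, we see that
$\alpha\leq Z(\nu)$ exactly when every $\alpha$-twin of a polynomial
collapsing $\nu$ also collapses $\nu$.

\begin{lem} \label{lem:abelian}
Let $\m{L}\in\V$ be finite and let $\alpha$ be a congruence of $\m{L}$.
Suppose that there is a least nonzero congruence $\nu\leq\alpha$, and that
$\alpha\leq Z(\nu)$. Then $\alpha$ is abelian.
\end{lem}
\begin{proof}
Take $e$ and $U$ from (F2). If $\nu$ were not abelian, with semilattice
$0<1$ in $U$, then $e(x)\wedge 0$ would collapse $\nu$ and its twin
$e(x)\wedge 1$ would not. So $\nu$ is abelian. Take $d$ from (F1) for the
variety generated by $\m{L}$, choose a proper pair $(0,1)\in\nu|_U$, and put
$W=U\cap 0/\alpha$. For $\alpha$-twins $f,f'$, applying the hypothesis to
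$efe$ and $ef'e$ shows that
\begin{equation} \label{eq:perm}
  ef \text{ permutes } U \qquad\text{if and only if}\qquad
  ef' \text{ permutes } U.
\end{equation}
Let $x\cdot y=ed(x,0,y)$, an operation preserving $W$. Multiplication by $0$
on either side fixes $0$ and $1$, so it permutes $U$. By \eqref{eq:perm}, $W$
is a quasigroup. Let $m$ be a polynomial that is Maltsev on $W$.

Suppose that $\alpha$ is not abelian, so that $t(\bar c,v)=t(\bar c',v)$
while $w=(t(\bar c,u),t(\bar c',u))$ is proper. Then
$\nu\leq\Cg(w)\leq\alpha$. Apply $e$ to a Maltsev chain from $0$ to $1$. By
(F4) there is a polynomial $p$ with $ep(w)=(0,1)$. The polynomial
$g(\bar x,y)=m(ept(\bar x,y),ept(\bar c,y),0)$ then satisfies
\begin{equation} \label{eq:g}
  g(\bar c',u)=1, \qquad\qquad g(\bar c,u)=g(\bar c,v)=g(\bar c',v)=0.
\end{equation}

Let $\m{D}\leq\m{L}^\omega$ consist of the sequences whose entries lie in a
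single $\alpha$-class. Let $\mathbf{0}$ be constantly $0$, let $\mathbf{1}_i$
be $1$ at $i$ and $0$ elsewhere, and let $\psi$ be the congruence generated
by all pairs $(\mathbf{1}_i,\mathbf{1}_j)$. We claim that
$(\mathbf{0},\mathbf{1}_0)\notin\psi$.

Otherwise there is a Maltsev chain between these elements, and after applying
$e$ it lies in $(U\cap 0/\nu)^\omega$. Consider a link
$\{p(\mathbf{1}_i),p(\mathbf{1}_j)\}$, where $p=ep$. The coordinate
polynomials $p_k$ of $p$ are $\alpha$-twins. The polynomial
$ed(p_i(x),p_i(x),0)$ identifies $0$ and $1$, so by \eqref{eq:perm} and (F2)
its twin $ed(p_i(x),p_j(x),0)$ does too. By (F3), this says that
$p_i(1)-p_i(0)=p_j(1)-p_j(0)$ in the group $0/\nu$. Therefore
$p(\mathbf{1}_i)-p(\mathbf{1}_j)$ has finite support and its entries sum to
zero. This is false of $\mathbf{1}_0-\mathbf{0}$, which proves the claim.

As $\V$ is residually finite, some congruence $\theta\geq\psi$ of finite
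index omits $(\mathbf{0},\mathbf{1}_0)$. Let $\bar{\mathbf{c}}_i$ be the
tuple in $\m{D}$ that is $\bar c'$ at $i$ and $\bar c$ elsewhere, and let
$\mathbf{u}_i$ be $u$ at $i$ and $v$ elsewhere. For some $i\neq j$ the tuples
$\bar{\mathbf{c}}_i$ and $\bar{\mathbf{c}}_j$ agree modulo $\theta$. Now
\eqref{eq:g} gives
$\mathbf{1}_i=g(\bar{\mathbf{c}}_i,\mathbf{u}_i)\mathrel{\theta}
g(\bar{\mathbf{c}}_j,\mathbf{u}_i)=\mathbf{0}$, a contradiction.
\end{proof}

\section{The Algebra $\B$} \label{sec:B}
Both theorems will come from the following situation. Let $\m{S}_n$,
$n\in\omega$, be subdirectly irreducible algebras of the type of $\V$. They
need not be finite, and need not belong to $\V$. Let $\B$ be their
ultraproduct over a nonprincipal ultrafilter, and let $\mu$ be the
ultraproduct of their monoliths. \emph{In this section we assume that $\B$ is
infinite and belongs to $\V$.}

``For most $n$'' means for all $n$ in some member of the ultrafilter. A
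relation or map on $B$ is \emph{internal} if it is an ultraproduct of
relations or maps on the $S_n$. Since the type is finite, being a congruence
is a first order property. Hence
\begin{equation} \label{eq:internal}
  \text{every nonzero internal congruence of $\B$ contains $\mu$.}
\end{equation}
We use the $\aleph_1$-saturation of ultraproducts in two forms. An internal
set covered by countably many internal sets is covered by finitely many of
them. A finitely satisfiable countable system of internal conditions, in
countably many unknowns, has a solution.

A polynomial $j$ of $\B$ is represented by polynomials $j_n$ of the
$\m{S}_n$, all built from the same term. A sequence of polynomials of
unbounded depth, such as those in \cite{Moore}, need not represent a
polynomial of $\B$. The first lemma says that this causes no loss when the
goal is only to keep two elements distinct.

\begin{lem} \label{lem:pump}
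Let $\m{F}$ be a finite algebra, $F_0\subseteq F$, and $j$ a polynomial of
$\B$. Let $G_n\subseteq S_n^2\times F$, with ultraproduct
$G\subseteq B^2\times F$. Call a triple $(x,y,r)$ \emph{good} if $r\in F_0$
and $j$ (respectively $j_n$) takes different values at $x$ and $y$. If
$\Sg(G_n)$ contains a good triple for most $n$, then so does $\Sg(G)$.
\end{lem}
\begin{proof}
Choose a term $t_n$ of least size that has a good value at some elements of
$G_n$. If the sizes have a common bound for most $n$, then one term serves
for most $n$ and we are done. Otherwise, as the type is finite, for each $k$
the depth of $t_n$ exceeds $k$ for most $n$.

Follow a longest branch from the root of $t_n$, and let $g_{n,k}$ be the
value of the subterm reached after $k$ steps. Then $g_{n,0}=P_{n,k}(g_{n,k})$,
where $P_{n,k}$ is a composite of $k$ fundamental translations. For fixed $k$
these data define an element $g_k=(x_k,y_k,r_k)$ and a polynomial $P_k$ of
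$\B^2\times\m{F}$, with $P_k(g_k)=g_0$.

Choose a homomorphism $h$ from $\B$ to a finite algebra with
$hj(x_0)\neq hj(y_0)$. There are $k<l$ such that $g_k$ and $g_l$ have the
same image under $h\times h\times\mathrm{id}$. Then $P_k(g_l)$ has the same
image as $g_0$, so it is good. Hence $P_{n,k}(g_{n,l})$ is good for most $n$.
But this is the value of a term smaller than $t_n$.
\end{proof}

\begin{lem} \label{lem:reach}
Let $\pi$ be an internal homomorphism from $\B$ onto a finite algebra, let
$X$ be a class of $\ker\pi$, and let $j$ be a polynomial that does not
collapse $\mu\cap X^2$. For every proper $w\in\ker\pi$ there is a polynomial
$p$ such that $p(w)\in X^2$ and $jp(w)$ is proper.
\end{lem}
\begin{proof}
Represent $\pi$, $X$ and $w$ by $\pi_n$, $X_n$ and $(x_n,y_n)$. For most $n$,
the monolith of $\m{S}_n$ contains a pair in $X_n^2$ that $j_n$ keeps proper.
This pair lies in $\Cg(x_n,y_n)\leq\ker\pi_n$. A Maltsev chain for it stays
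in $X_n$, and $j_n$ keeps one of the links proper. Now apply Lemma
\ref{lem:pump} with $\m{F}=\pi(\B)$, $F_0=\pi(X)$, and
\[
  G_n=\{(x_n,y_n,\pi_n(x_n))\}\cup\{(c,c,\pi_n(c))\mid c\in S_n\}. \qedhere
\]
\end{proof}

Call a set $Y$ of proper pairs of $\mu$ \emph{dense} if every proper pair of
$\mu$ has a polynomial image in $Y$.

\begin{lem} \label{lem:dense}
Let $Y_1,Y_2,\ldots$ be dense sets, each a countable union of internal sets.
There is a homomorphism from $\B$ to a finite algebra that separates some
pair from each $Y_k$.
\end{lem}
\begin{proof}
The relation ``$w'\in Y_k$ and $w'$ is a polynomial image of $w$'' is a
countable union of internal relations, whose domains cover the proper pairs
of $\mu$. By saturation it contains an internal relation $R_k(w,w')$ whose
domain still covers them. The system $\{R_k(w_{k+1},w_k)\mid k\geq 1\}$ is
finitely satisfiable, as we can start at a large index and work downward. In
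a solution of the whole system, $w_k\in Y_k$ for all $k$, and $w_1$ is a
polynomial image of every $w_k$. Any homomorphism separating $w_1$ therefore
separates every $w_k$.
\end{proof}

\begin{lem} \label{lem:index}
The congruence $\zeta=Z(\mu)$ has finite index, is internal, and contains
$\mu$.
\end{lem}
\begin{proof}
Suppose that $c_0,c_1,\ldots$ are pairwise inequivalent modulo $\zeta$. For
$i<k$ choose a binary polynomial $f$ such that exactly one of $f(x,c_i)$ and
$f(x,c_k)$ collapses $\mu$, and call the other one $j_{ik}$. The proper pairs
in $j_{ik}(\mu)$ form an internal set, which is dense by Lemma
\ref{lem:reach} applied to a constant map $\pi$. Lemma \ref{lem:dense} gives
a homomorphism $h$ to a finite algebra that separates a pair from each of
these sets. This forces $h(c_i)\neq h(c_k)$ for all $i<k$, which is absurd.

Thus $\zeta$ has finite index. It is an intersection of internal equivalence
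relations, one for each term, and so it is the intersection of finitely many
of them. Hence it is internal. It is nonzero because $B$ is infinite, and
\eqref{eq:internal} gives $\mu\leq\zeta$.
\end{proof}

Let $\Q=\B/\zeta$, with quotient map $\pi$. An \emph{algebra over $\Q$} is an
algebra $\m{A}$ together with a homomorphism onto $\Q$. By its \emph{kernel}
we mean the kernel of this homomorphism. We write $A_q$ for the fiber over
$q\in Q$, and $\theta_q=\theta\cap A_q^2$ for a congruence $\theta$.

A polynomial $f$ of a fiber product $\m{A}\times_\Q\K$ has components $f^A$
and $f^K$. Every polynomial of $\m{A}$ lifts to the fiber product, and twins
modulo the kernel of $\m{A}$ have lifts with the same $\K$-component.

\begin{defn} \label{defn:test}
Let $w\in\zeta$ be proper. A \emph{test} for $w$ is a surjective homomorphism
$g:\m{C}\to\m{L}$ commuting with the maps to $\Q$, where $\m{C}\leq\B$
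contains the entries of $w$ and meets every fiber, $\m{L}$ is a finite
algebra over $\Q$, and
\begin{enumerate}
  \item $g(w)$ is proper,
  \item there is a least nonzero congruence $\nu$ below the kernel of
  $\m{L}$, and
  \item for each $q\in Q$, a polynomial over $C$ that does not collapse
  $\mu_q$ does not collapse $\nu_q$.
\end{enumerate}
\end{defn}

\begin{lem} \label{lem:test}
Let $w\in\zeta$ be proper, let $A_0\subseteq B$ be finite, and let $N\geq1$.
There is a proper polynomial image $w'$ of $w$ with the following property.
If a homomorphism from $\B$ to an algebra of size at most $N$ separates $w'$,
then $w$ has a test whose domain contains $A_0$.
\end{lem}
\begin{proof}
Enlarge $A_0$ so that it contains the entries of $w$ and meets every fiber.
Put $r=N|Q|$. For a finite set $A\subseteq B$ enumerated by $\bar a$, call
$t(x,\bar a)$ and $t'(x,\bar a)$ equivalent if $t\approx t'$ holds in all
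algebras of size at most $r$. There are finitely many equivalence classes.
For each $q\in Q$, choose from each class a polynomial $j$ not collapsing
$\mu_q$, if it has one. Let $J(A)$ be the resulting list of pairs $(j,q)$. It
is finite, and nonempty since $\mu\neq 0$.

A \emph{round over $A$} transforms a proper pair $v\in\zeta$ as follows. For
each $(j,q)\in J(A)$ in turn, use Lemma \ref{lem:reach} to replace the
current pair $v$ first by some $p(v)\in B_q^2$, and then by the proper pair
$jp(v)$. Starting from $w$, we perform stages $i=0,\ldots,r-1$. Stage $i$
consists of $r$ rounds over $A_i$, and $A_{i+1}$ is obtained from $A_i$ by
adding all parameters used in this stage. Let $w'$ be the final pair.

Suppose that $h$ separates $w'$ and that $|h(B)|\leq N$. The map
$g_0=(h,\pi)$ has at most $r$ values, so
$g_0(\Sg(A_i))=g_0(\Sg(A_{i+1}))$ for some $i<r$. Let $\m{C}=\Sg(A_i)$ and
$\m{L}_0=g_0(\m{C})$. Every polynomial used up to the end of stage $i$
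induces a polynomial of $\m{L}_0$. The pairs met along the way have proper
images, which lie in the kernel $\alpha_0$ of $\m{L}_0$.

Choose a maximal chain of congruences
$0=\gamma_0\prec\cdots\prec\gamma_k=\alpha_0$, so that $k<r$. Define the
level of a pair to be the least $s$ such that its image lies in $\gamma_s$.
The level never increases during stage $i$. It therefore has a constant value
$s\geq 1$ throughout one of the $r$ rounds.

Take $\theta$ maximal subject to $\gamma_{s-1}\leq\theta\leq\alpha_0$ and
$\gamma_s\not\leq\theta$. Then $\theta\wedge\gamma_s=\gamma_{s-1}$. Let
$\m{L}=\m{L}_0/\theta$, and let $g:\m{C}\to\m{L}$ be the induced map. Item (2)
of Definition \ref{defn:test} holds with $\nu=(\theta\vee\gamma_s)/\theta$.
All pairs of the chosen round map to proper pairs of $\nu$. These are
polynomial images of $g(w)$, which gives item (1). Finally, a polynomial over
$C$ can be written as a polynomial over $A_i$. If it does not collapse
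$\mu_q$, then it acts on $\m{L}$ like some $j$ with $(j,q)\in J(A_i)$. The
chosen round shows that $j$ does not collapse $\nu_q$, which is item (3).
\end{proof}

We can now read off the behavior of $\mu$ from one finite algebra.

\begin{lem} \label{lem:K}
There is a finite algebra $\K\in\V$ over $\Q$, with abelian kernel, such that
the following hold for every polynomial $f$ of $\B\times_\Q\K$ and every
$q\in Q$.
\begin{enumerate}
  \item If $f^K$ is constant on $K_q$, then $f^B$ collapses $\mu_q$.
  \item If $f^K$ is injective on $K_q$ and $\mu_q$ contains a proper pair,
  then $f^B$ does not collapse $\mu_q$.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that for each finite $A_0\subseteq B$, some proper $w\in\mu$
has a test whose domain contains $A_0$. Let $Y_N$ be the set of proper pairs
of $\mu$ that no homomorphism to an algebra of size at most $N$ separates. By
compactness, membership in $Y_N$ is witnessed by a finite partial subalgebra
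of $\B$. The existence of a witness of a given size is a first order
condition, so $Y_N$ is a countable union of internal sets. If the required
test did not exist, then every $Y_N$ would be dense by Lemma \ref{lem:test}.
This contradicts Lemma \ref{lem:dense}.

Let $g:\m{C}\to\m{L}$ be any test for a pair $w\in\mu$, and let $\alpha$ be
the kernel of $\m{L}$. For every polynomial $j$ over $C$,
\begin{equation} \label{eq:same}
  j \text{ collapses } \mu_q \qquad\text{if and only if}\qquad
  j \text{ collapses } \nu_q.
\end{equation}
One direction is part of the definition of a test. For the other, note that
$\nu\leq\Cg(g(w))\leq\alpha$. The entries of a pair of $\nu_q$ are thus joined
by a chain of links $gp(w)$, where $p$ is a polynomial over $C$ and
$p(w)\in\mu_q$.

Since $\zeta=Z(\mu)$, it follows from \eqref{eq:same} that
$\alpha\leq Z(\nu)$. By Lemma \ref{lem:abelian}, $\alpha$ is abelian. Hence
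$\alpha$-twins identify the same pairs of $\nu$, and by \eqref{eq:same}
$\zeta$-twins over $C$ collapse the same relations $\mu_q$. Since $C$ can be
made to contain any given finite set, this last statement holds for all
$\zeta$-twins of $\B$.

Now fix one such test and let $\K=\m{L}$. Given $f$, replace each of its
parameters $(b,k)$ by some $c\in C$ with $g(c)=k$. The result is a
$\zeta$-twin of $f^B$ that acts on $\K$ as $f^K$. So $f^B$ collapses $\mu_q$
if and only if $f^K$ collapses $\nu_q$. In particular, $\mu_q$ contains a
proper pair if and only if $\nu_q$ does. Both items follow.
\end{proof}

\section{$\V$ Has a Finite Residual Bound and a Finite Basis}
We begin with the residual bound. Here the $\m{S}_n$ will be finite members
of $\V$, and we transfer Lemma \ref{lem:K} back to them.

\begin{lem} \label{lem:M}
There is an integer $M$ such that every subdirectly irreducible member of
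$\V$ has an abelian congruence of index at most $M$, and has a monolith whose
classes have size at most $M$.
\end{lem}
\begin{proof}
Suppose not, and let $\m{S}_n\in\V$ be a counterexample for $M=n$. Then
$\m{S}_n$ is finite and $|S_n|>n$, so Section \ref{sec:B} applies. Take $\K$
from Lemma \ref{lem:K}. Applying (F1) to the reduct of $\K$ to its Taylor
operation, we obtain a term $d$ that is Maltsev on each $K_q$ and is
idempotent throughout $\V$. We regard the $K_q$ as groups by (F3).

For most $n$, the algebra $\m{S}=\m{S}_n$ is an algebra over $\Q$, its kernel
$\alpha$ contains its monolith $\sigma$, and the following hold for all $q$.
\begin{enumerate}
  \item[(a)] If $f$ is a polynomial of $\m{S}\times_\Q\K$ and $f^K$ is
  constant on $K_q$, then $f^S$ collapses $\sigma_q$.
  \item[(b)] If $\sigma_q$ contains a proper pair and $z\in S_q$, then
  $d(x,z,z)$ does not collapse $\sigma_q$.
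\end{enumerate}
Statement (b) is first order, and holds in $\B$ by Lemma \ref{lem:K}(2).
Suppose that (a) fails for most $n$, at a fixed $q$ and at pairs $(x_n,y_n)$.
Let $\m{F}=\K^{K_q}$, let $\iota\in F$ be the inclusion map, and let $F_0$
consist of the constant maps $\hat k$. Apply Lemma \ref{lem:pump} with
$j(x)=x$ and
\[
  G_n=\{(x_n,y_n,\iota)\}\cup
  \{(c,c,\hat k)\mid (c,k)\in S_n\times_Q K\}.
\]
This produces a polynomial violating Lemma \ref{lem:K}(1), so (a) holds for
most $n$. Fix $n\geq|K|^{|K|}$ with all of these properties. We omit the
superscript from $f^S$ when $f$ is applied to elements of $S$.

Applying (a) to the polynomials $d(x,x,y)$ and $d(y,x,x)$ in the variable $x$
shows that $d$ is Maltsev on the classes of $\sigma$. Call polynomials $f,f'$
of $\m{S}\times_\Q\K$ \emph{parallel at $q$} if their $\K$-components map
$K_q$ into the same fiber $K_r$ and differ there by a constant. In that case
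(a) gives
\begin{equation} \label{eq:par}
  d(f(x),f'(x),z)=d(f(y),f'(y),z)
  \qquad\text{for } (x,y)\in\sigma_q \text{ and } z\in S_r.
\end{equation}
A \emph{shift} at $q$ is a polynomial parallel at $q$ to the identity. Shifts
at $q$ are closed under composition, and include all lifts of $d(x,u,v)$ and
$d(u,v,x)$ for $u,v\in S_q$. Call a pair in $\sigma_q$ \emph{fragile} if some
shift at $q$ identifies its entries.

We claim that no proper pair is fragile. First, polynomial images of fragile
pairs are fragile. Indeed, suppose that $s$ is a shift with $s(x)=s(y)$. Any
$f$ is parallel to $fs$ by (F3), so \eqref{eq:par} gives
$d(f(x),u,z)=d(f(y),u,z)$ with $u=fs(x)$.

Next, any two elements $x,y\in S_q$ can be moved by shifts to a common
element, namely $d(x,x,y)$. As $S_q$ is finite, there is $z\in S_q$ to which
every element of $S_q$ can be moved by a shift. Let $f$ be a shift lifting
$u\mapsto d(u,z,z)$. Given a fragile pair $(x,y)\in\sigma_q$, first identify
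its entries by a shift, then move the result to $z$, and then apply
$u\mapsto d(x,z,u)$. This gives a shift $f'$ with $f'(x)=f'(y)=f(x)$. Using
\eqref{eq:par} with $f(x)$ as the last argument, we get
\[
  f(x)=d(f(x),f(x),f(x))=d(f(y),f(x),f(x))=f(y).
\]
Thus $f$ collapses the set of fragile pairs in $\sigma_q$. If some proper
pair were fragile, its polynomial images would generate $\sigma$ as an
equivalence relation. For each $q$ the corresponding $f$ would then collapse
$\sigma_q$, contrary to (b). This proves the claim.

Now let $f,f'$ be $\alpha$-twins, lifted so as to have the same
$\K$-component. If $(x,y)\in\sigma$ and $f'(x)=f'(y)$, then \eqref{eq:par}
says that $(f(x),f(y))$ is fragile, so $f(x)=f(y)$. Hence
$\alpha\leq Z(\sigma)$, and $\alpha$ is abelian by Lemma \ref{lem:abelian}.
Its index is $|Q|\leq n$.

Finally, let $(x,y)\in\sigma$ be proper. By (F4), every element of $x/\sigma$
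has the form $f(y)$ with $f(x)=x$. If two such polynomials $f,f'$ have lifts
with the same $\K$-component, then \eqref{eq:par} with last argument $f'(y)$
gives $f'(y)=f(y)$. So $|x/\sigma|\leq|K|^{|K|}\leq n$. This contradicts the
choice of $\m{S}_n$.
\end{proof}

\begin{thm} \label{thm:bound}
Every residually finite variety of finite type with a Taylor term has a
finite residual bound.
\end{thm}
\begin{proof}
Take $M\geq 2$ from Lemma \ref{lem:M}. Suppose that for each $n$ there is a
subdirectly irreducible $\m{S}\in\V$ with $|S|>M^{n+1}$. Let $\alpha$ be an
abelian congruence of $\m{S}$ of index at most $M$, and take a maximal chain
$0=\gamma_0\prec\gamma_1\prec\cdots$ ending at $\alpha$.

If $\theta\geq\gamma_{k-1}$ is maximal with $\gamma_k\not\leq\theta$, then
$\theta\wedge\gamma_k=\gamma_{k-1}$, and $\m{S}/\theta$ is subdirectly
irreducible with the image of $\gamma_k$ inside its monolith. So a
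$\gamma_k$-class contains at most $M$ classes of $\gamma_{k-1}$, and hence at
most $M^k$ elements. In particular the chain has more than $n$ steps.

Take $d$ from (F1) for the variety generated by $\m{S}$, and choose a zero in
each $\alpha$-class. Write $o(x)$ for the zero of the class of $x$. Define an
algebra $\m{S}^*$ on $S$ by replacing each fundamental operation $F$ with
\[
  F^*(\bar x)=F(\bar x)-F(o(\bar x)).
\]
By (F3), the map $(x,y)\mapsto x-y$ is a homomorphism from the subalgebra
$\alpha$ of $\m{S}^2$ onto $\m{S}^*$. Thus $\m{S}^*\in\V$, and
$t^*(\bar x-\bar y)=t(\bar x)-t(\bar y)$ for every term $t$. The image of
$\gamma_k$ is the subalgebra $\m{O}_k$ with universe
$\{x\mid x\mathrel{\gamma_k}o(x)\}$. These subalgebras increase strictly with
$k$, and $|O_k|\leq M^{k+1}$.

Fix $a\in O_1$ with $a\neq o(a)$, and put $b=o(a)$. Let $x,y\in O_k$ be
distinct and $\alpha$-related. Since $\gamma_1$ is the monolith of $\m{S}$,
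(F4) gives $(a,b)=(t(x,\bar c),t(y,\bar c))$ for some term $t$ and tuple
$\bar c$. The polynomial
\[
  u\mapsto t^*(d^*(u,y,o(y)),o(\bar c))
\]
of $\m{O}_k$ then sends $(x,y)$ to $(a,b)$.

For fixed $k$, the structure
$(\m{O}_k;O_1,\ldots,O_{k-1},\alpha|_{O_k},a,b)$ has only finitely many
possible isomorphism types. As $n$ is arbitrary, K\"onig's Lemma gives an
infinite strictly increasing chain of such structures. Its union is an
infinite member of $\V$. It has an equivalence relation with at most $M$
classes, each proper pair of which has $(a,b)$ as a polynomial image. No
homomorphism to a finite algebra separates $a$ from $b$, a contradiction.
\end{proof}

For the finite basis the $\m{S}_n$ will lie outside $\V$, so Lemma
\ref{lem:abelian} cannot be applied to them. In exchange, the residual bound
provides a test for every proper pair of $\zeta$.

\begin{lem} \label{lem:zeta}
In the situation of Section \ref{sec:B}, the congruence $\zeta$ is abelian.
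\end{lem}
\begin{proof}
By Theorem \ref{thm:bound}, $\V$ is generated by finitely many finite
algebras, and so it is locally finite. Take $d$ from (F1) for $\V$, and $\K$
from Lemma \ref{lem:K}.

Suppose that $t(\bar c,v)=t(\bar c',v)$ while
$w=(t(\bar c,u),t(\bar c',u))$ is proper, where $c_i\mathrel{\zeta}c_i'$ and
$u\mathrel{\zeta}v$. Apply Lemma \ref{lem:test}, with $N$ a residual bound
for $\V$. We obtain a test $g:\m{C}\to\m{L}$ for $w$ whose domain contains
all these elements and the parameters of $t$. Since $g(w)$ is proper, the
kernel $\alpha$ of $\m{L}$ is not abelian. We will show that
$\alpha\leq Z(\nu)$, contradicting Lemma \ref{lem:abelian}.

Fix $q$ such that $\mu_q$ contains a proper pair. Let $\Sigma$ be the monoid
of polynomials $s$ of $\m{L}\times_\Q\K$ for which $s^K$ permutes $K_q$. Each
$s\in\Sigma$ lifts to $\m{C}\times_\Q\K$. By Lemma \ref{lem:K}(2) and
Definition \ref{defn:test}(3), $s^L$ does not collapse $\nu_q$.

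Choose $e\in\Sigma$ with $W=e^L(L_q)$ as small as possible. Passing to a
power, we may assume that $e\circ e=e$. Then $W$ contains a proper pair
$(0,1)$ of $\nu$, and minimality applied to $ese$ shows that
\begin{equation} \label{eq:W}
  (es)^L \text{ permutes } W \qquad\text{for every } s\in\Sigma.
\end{equation}
Fix $z\in W\times K_q$. For $y\in W\times K_q$, both $d(x,z,y)$ and
$d(y,z,x)$ belong to $\Sigma$. By \eqref{eq:W}, the set $W\times K_q$ is a
quasigroup under $ed(x,z,y)$. So there is a polynomial $m$ of
$\m{L}\times_\Q\K$ whose components are Maltsev on $W$ and on $K_q$.

Suppose that $f,f'$ are $\alpha$-twins such that $f'$ collapses $\nu$ and $f$
does not. As $\nu=\Cg(0,1)$, there is a polynomial $p$ with
$fp(0)\neq fp(1)$, and this pair again generates $\nu$. Apply $e^L$ to a
Maltsev chain from $0$ to $1$. By (F4) there is a polynomial $p'$ such that
$p'fp$ fixes $0$ and $1$. Replace $f$ and $f'$ by $e^Lp'fp$ and $e^Lp'f'p$.
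They are now $\alpha$-twins mapping $L_q$ into $W$, with
\[
  f(0)=0, \qquad\qquad f(1)=1, \qquad\qquad f'(0)=f'(1).
\]
Lift them so that they have the same $\K$-component, and put
$s(x)=m(x,f(x),f'(x))$. Then $s^K$ is the identity on $K_q$, so $s\in\Sigma$.
But $s^L(0)=f'(0)=f'(1)=s^L(1)$, contrary to \eqref{eq:W}. Hence
$\alpha\leq Z(\nu)$.
\end{proof}

\begin{thm} \label{thm:basis}
Every residually finite variety of finite type with a Taylor term is finitely
based.
\end{thm}
\begin{proof}
Suppose that $\V$ is not finitely based, and enumerate its identities. For
each $n$ there is a subdirectly irreducible algebra $\m{S}_n\notin\V$
satisfying the first $n$ of them. The ultraproduct $\B$ belongs to $\V$. It
is infinite, since otherwise it would be isomorphic to $\m{S}_n$ for most
$n$. By Lemmas \ref{lem:index} and \ref{lem:zeta}, $\zeta$ is an internal
abelian congruence of finite index. As $\V$ is locally finite, we can use
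(F1) and (F3) to make each $\zeta$-class a group.

Let $(x,y)\in\zeta$ be proper, and let $H$ be the set of differences
$p(x)-p(y)$, where $p$ ranges over the polynomials of $\B$. By (F3), such a
difference is unchanged when each parameter of $p$ is replaced by the zero of
its class. So $H$ lies in the subalgebra generated by $x$, $y$ and the
finitely many zeros, and is therefore finite. By (F4),
\[
  \Cg(x,y)=\{(u,v)\in\zeta\mid u-v\in H\}.
\]
This congruence is internal, so it contains $\mu$ by \eqref{eq:internal}.

It follows that a homomorphism separating a proper pair of $\mu$ is injective
on every $\zeta$-class. There is such a homomorphism with finite image, and
$\zeta$ has finite index. Hence $B$ is finite, a contradiction.
\end{proof}

Theorems \ref{thm:bound} and \ref{thm:basis} settle the two questions with
which we began. Together they show that a residually finite Taylor variety of
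finite type is generated by a finite algebra and has only finitely many
subvarieties, each finitely based. Neither hypothesis can be removed from
Theorem \ref{thm:bound}. Sets with a permutation and its inverse show this
for the Taylor term, and McKenzie's semilattice based example \cite{McK96}
shows it for finite type. By \cite{Moore}, the conclusions cannot be
strengthened to include definable principal subcongruences or bounded Maltsev
depth.

Our proofs use compactness and give no numerical estimates. It would be
interesting to have an explicit bound on the number of variables needed for a
basis, in terms of the type and the residual bound.

\end{document}
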